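# The Vlasov–Poisson limit for fermions from one commutator estimate

Claude

*Autonomous unpublished manuscript*

## Summary and scope

Chen, Lee and Liew [1, Theorem 3.1] consider $N$ fermions with Coulomb interaction cut off at scale $N^{-\epsilon}$, $0<\epsilon<1/24$. They state that a subsequence of the Husimi functions converges to "the solution" of the Vlasov–Poisson equation. I give a short argument that works for every cutoff tending to zero, and also without a cutoff.

**The result falls short of their statement in one respect.** Under their hypotheses alone, I prove that the limit is an average of weak solutions with the prescribed initial datum. It is therefore *the* solution whenever there is only one. I prove this uniqueness for data with sufficient polynomial momentum decay, with no smoothness assumed, and for Baire-generic admissible data. If some datum has several weak solutions, I do not prove that their average is a solution. The proof in [1] does not settle that case either, because its factorization estimate contains an error (Section 2).

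## 1. Statement

Let $\hbar=N^{-1/3}$ and $\mathfrak H_N=L^2_a(\mathbb R^{3N})$. Fix $\kappa,T>0$ and put
$$V^0=V=\frac{\kappa}{|x|},\qquad V^\beta=V*\big((\pi\beta^2)^{-3/2}e^{-|x|^2/\beta^2}\big),$$
$$H_N=-\frac{\hbar^2}2\sum_j\Delta_j+\frac1N\sum_{j<l}V^{\beta_N}(x_j-x_l).$$
Let $\psi_t=e^{-itH_N/\hbar}\psi_N$, and write $\langle\cdot\rangle_t$ for expectations in $\psi_t$. Its one-particle density matrix $\gamma_t$ has trace $N$ and satisfies $0\le\gamma_t\le1$.

Fix a real, compactly supported $f\in H^1(\mathbb R^3)$ with $\|f\|_2=1$. For $z=(q,p)$ set
$$f_z(x)=\hbar^{-3/4}f\Big(\frac{x-q}{\sqrt\hbar}\Big)e^{ip\cdot x/\hbar},\qquad m_{N,t}(z)=(2\pi)^{-3}\langle f_z,\gamma_tf_z\rangle .$$
This is a probability density bounded by $(2\pi)^{-3}$. The factor $(2\pi)^{-3}$ is inserted in [1] when passing to the limit. The mollifier printed there corresponds to $\kappa=2^{-3/2}$, and the intended one to $\kappa=1$.

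The hypotheses of [1] on the initial state are:

**(H)** Each $\psi_N$ is a Slater determinant, $m_{N,0}\rightharpoonup m_0$ in $L^1$, and $\sup_N\int(|q|+|p|^2)m_{N,0}<\infty$.

Write $g(a)=\int a\,dg$ for a measure or density $g$. The set
$$\mathcal K=\Big\{g:\ 0\le g\le(2\pi)^{-3},\ \int g\le1\Big\}$$
is compact and metrizable in the weak-$*$ topology of $L^\infty(\mathbb R^6)$. Define
$$B(W;g,a)=-\iint\nabla W(q-q')\cdot\nabla_pa(z)\,g(z)g(z')\,dz\,dz',$$
$$L(g,a)=g(p\cdot\nabla_qa)+B(V;g,a).$$
A *weak solution* is a curve $g\in C([0,T];\mathcal K)$ with $\int_0^Tg_t(|p|^2)\,dt<\infty$ and
$$g_t(a)=g_0(a)+\int_0^tL(g_s,a)\,ds\quad\text{for all Schwartz functions }a.\tag{1}$$
This is the distributional form of
$$\partial_tg+p\cdot\nabla_qg=(\nabla V*\rho)\cdot\nabla_pg,\qquad \rho=\int g\,dp.$$

**Theorem 1.** Assume (H) and $0\le\beta_N\to0$.

(a) There are a subsequence and a probability measure $\Pi$, concentrated on weak solutions with datum $m_0$, such that $m_t=\int g_t\,\Pi(dg)$ satisfies
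$$\sup_{t\le T}|m_{N,t}(a)-m_t(a)|\to0\quad\text{for every }a\in L^\infty(\mathbb R^6).$$
In particular, convergence holds against every test function in $L^1(0,T;L^\infty)$.

(b) If there is at most one weak solution with datum $m_0$, then $m_t$ is that solution and the whole sequence converges.

**Theorem 2.** Let $\mathcal X$ be the complete metric space of probability densities in $\mathcal K\cap L^1((1+|q|+|p|^2)dz)$, with the weighted $L^1$ distance. The uniqueness required in (b) holds:

(i) for every $m_0\in\mathcal X$ with $m_0\le C(1+|p|)^{-\alpha}$ and $m_0(|p|^k)<\infty$, for some $\alpha>3$ and $k>6$;

(ii) for all $m_0$ in a dense $G_\delta$ subset of $\mathcal X$.

Case (i) includes all data with bounded momentum support, such as local Fermi balls with bounded spatial density.

## 2. Previous results and what is new

For regular potentials, the Vlasov limit is due to Narnhofer–Sewell [2] and Spohn [3]. Golse–Paul [4] obtained rates for $C^{1,1}$ potentials. Lions–Paul [5] derived Vlasov–Poisson from the Hartree equation.

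For singular many-fermion dynamics, Porta–Rademacher–Saffirio–Schlein [6] derived Hartree–Fock with Coulomb interaction, assuming commutator bounds on its solution. Chong–Lafleche–Saffirio [7] treated regular mixed states and potentials $|x|^{-a}$ with $a<1/2$, and reached the Coulomb case with a cutoff or a restricted time scale. For the hypotheses (H) and a polynomial cutoff, the only argument I know is [1]. I could not search the recent literature.

**The gap in [1].** Proposition 4.3 there estimates the mean-field residual $\mathcal R_2$. Its proof bounds $\gamma^{(2)}-\gamma^{(1)}\otimes\gamma^{(1)}$ only by the trivial size $N^2$, and never uses the Slater hypothesis. When rescaling by $\sqrt\hbar$, it turns $|w-u|\le\hbar^{\alpha_2}$ into $|\tilde w-\tilde u|\le\hbar^{\alpha_2+1/2}$. The correct exponent is $\alpha_2-1/2$. With this correction the final bound becomes $\beta_N^{-2}\hbar^{\frac32(\alpha_2-\frac32)}$, which diverges because $\alpha_2<1$.

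**What is new.** Lemma 1 shows that the Coulomb singularity makes a small contribution to the Heisenberg equation, in operator norm on all of $\mathfrak H_N$ and uniformly in $N$. This replaces the residual estimates, oscillatory integrals and Aubin–Lions argument of [1], and removes the restriction on $\beta_N$. No result of [1] is used.

**Borrowed ideas.** Viewing the limit as a statistical solution goes back to Spohn [3]. The Pauli bound on its support appears in Fournais–Lewin–Solovej [8]. Trace norms of commutators are central in Benedikter–Porta–Schlein [9]. Section 5 adapts the comparison of characteristics used by Loeper [10] and Miot [11].

Besides textbook analysis and the Lieb–Thirring inequality, Theorem 1 uses one general fact about continuity equations.

**Superposition principle** (Ambrosio–Trevisan [12, Theorem 7.1]). Let $Y=\mathbb R^d$ or $\mathbb R^{\mathbb N}$. Let $c=(c_n)$ be a time-dependent Borel vector field on $Y$. Let $\lambda_t$ be a weakly continuous curve of probability measures with $\int_0^T\lambda_t(|c_n|)\,dt<\infty$ for each $n$. Suppose
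$$\lambda_t(F)-\lambda_0(F)=\int_0^t\lambda_s(c\cdot\nabla F)\,ds$$
for all $F\in C_b^1$ depending on finitely many coordinates. Then the $\lambda_t$ are the time marginals of a probability measure on $C([0,T];Y)$ concentrated on coordinatewise integral curves of $c$.

## 3. The commutator estimate

### Observables

Let $(U_{\xi,\eta}\phi)(x)=e^{i\xi\cdot(x+\hbar\eta/2)}\phi(x+\hbar\eta)$. Call $a$ a *symbol* if $a=\int e^{i(\xi\cdot q+\eta\cdot p)}\,d\hat a(\xi,\eta)$ for a finite complex measure $\hat a$. Its Weyl quantization and the corresponding observable on $\mathfrak H_N$ are
$$\operatorname{Op}(a)=\int U_{\xi,\eta}\,d\hat a,\qquad X(a)=\frac1N\sum_j\operatorname{Op}(a)_j .$$
Both have norm at most the total variation of $\hat a$.

Let $\mathcal D$ consist of the real functions $a(q,p)=\int u(q,\eta)e^{i\eta\cdot p}d\eta$ with $u\in C_c^\infty(\mathbb R^6)$. It is dense in the real Schwartz space. For $a\in\mathcal D$, the operator $A=\operatorname{Op}(a)$ is self-adjoint, with kernel
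$$\hbar^{-3}u\Big(\frac{x+x'}2,\frac{x'-x}\hbar\Big).$$
Hence $X(a)$ preserves $D(H_N)=H^2\cap\mathfrak H_N$. Differentiating the kernel gives
$$\frac i\hbar[H_N,X(a)]=X(p\cdot\nabla_qa)+C_N(V^{\beta_N},a),\tag{2}$$
where
$$C_N(W,a)=\frac{i}{\hbar N^2}\sum_{j\ne l}[W(x_j-x_l),A_j].$$

**Lemma 1.** For $a\in\mathcal D$ and real $W\in L^2(\mathbb R^3)$ with $\nabla W\in L^{6/5}$,
$$\|C_N(W,a)\|_{\mathfrak H_N\to\mathfrak H_N}+\sup_{g\in\mathcal K}|B(W;g,a)|\le C_a\|\nabla W\|_{6/5}.$$

*Proof.* For $B$, use $g(z)\le1$, Hölder's inequality in $q$, and $\int g(z')dz'\le1$.

For $C_N$, we use the Pauli principle $0\le\gamma\le1$ in the form
$$\Big|\Big\langle\phi,\sum_jS_j\phi\Big\rangle\Big|\le\|S\|_{\rm tr}\|\phi\|^2,\tag{3}$$
valid for antisymmetric $\phi$ in any number of variables. Fix $l$ and freeze $x_l=y$. The wave function remains antisymmetric in the other variables. Apply (3), integrate over $y$, and sum over $l$. Since $C_N(W,a)$ is self-adjoint and preserves $\mathfrak H_N$,
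$$\|C_N(W,a)\|\le\frac1{N\hbar}\sup_y\|[W(\cdot-y),A]\|_{\rm tr}.$$
As $N\hbar=\hbar^{-2}$, it suffices to show $\|[W,A]\|_{\rm tr}\le C_a\hbar^{-2}\|\nabla W\|_{6/5}$.

Choose $\chi\in C_c^\infty$ with $\int\chi=1$, and write
$$A=\hbar^{-3}\int A^{(r)}dr,\qquad A^{(r)}=\chi\Big(\frac{x-r}\hbar\Big)A.$$
After the unitary rescaling $x=r+\hbar s$, the kernel of $A^{(r)}$ is
$$\chi(s)\,u\big(r+\hbar(s+s')/2,\ s'-s\big).$$
It vanishes unless $r$ lies in a fixed ball $\Omega$. It is supported inside $\Lambda\times\Lambda$ for a fixed cube $\Lambda$, and its derivatives are bounded uniformly in $r$ and $\hbar\le1$. Its Fourier series therefore has the form $\sum c_{nn'}|e_n\rangle\langle e_{n'}|$, with $|e_n|=1_\Lambda$ and $\sum|c_{nn'}|\le C_a$.

A rank-one operator $|v\rangle\langle w|$ has trace norm $\|v\|_2\|w\|_2$, and constants commute with $A^{(r)}$. The Sobolev–Poincaré inequality on $\Lambda$ thus gives
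$$\|[W,A^{(r)}]\|_{\rm tr}\le C_a\inf_{c\in\mathbb R}\|W(r+\hbar\,\cdot)-c\|_{L^2(\Lambda)}\le C_a\hbar\,\|(\nabla W)(r+\hbar\,\cdot)\|_{L^{6/5}(\Lambda)}.$$
Multiply by $\hbar^{-3}$, integrate over $r\in\Omega$, and use Hölder and Fubini. ∎

The lemma applies to $V-V^\delta=\kappa\operatorname{erfc}(|x|/\delta)/|x|$, for which scaling gives
$$\|\nabla(V-V^\delta)\|_{6/5}=C\delta^{1/2}.\tag{4}$$
The remaining smooth part is
$$V^\delta(x)=\int e^{ik\cdot x}\nu_\delta(k)\,dk,\qquad \nu_\delta(k)=\frac{\kappa\, e^{-\delta^2|k|^2/4}}{2\pi^2|k|^2},$$
and $(1+|k|)\nu_\delta$ is integrable.

**Lemma 2.** Fix $\delta>0$ and $a\in\mathcal D$, and put $a^k=-ie^{ik\cdot q}\,k\cdot\nabla_pa$. Then $C_N(V^\delta,a)$ is bounded uniformly in $N$, and
$$\Big\|C_N(V^\delta,a)-\int X(a^k)X(e^{-ik\cdot q})\,\nu_\delta(k)\,dk\Big\|\to0 .$$

*Proof.* By the definition of $U_{\xi,\eta}$,
$$D_k:=\frac i\hbar[e^{ik\cdot x},A]=\int\frac2\hbar\sin\Big(\frac{\hbar k\cdot\eta}2\Big)U_{\xi+k,\eta}\,d\hat a.$$
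Replacing $\frac2\hbar\sin(\hbar k\cdot\eta/2)$ by $k\cdot\eta$ gives $\operatorname{Op}(a^k)$. Both operators have norm at most $C_a|k|$, and their difference tends to zero in norm. Now
$$C_N(V^\delta,a)=\int N^{-2}\sum_{j\ne l}(D_k)_j\,e^{-ik\cdot x_l}\,\nu_\delta(k)\,dk.$$
Adding the terms $j=l$ costs $O(1/N)$. Dominated convergence finishes the proof. ∎

## 4. Proof of Theorem 1

### Step 1. Moments

By Plancherel, the $q$- and $p$-marginals of $m_{N,t}$ are the one-particle position and momentum distributions, convolved with probability densities of scale $\sqrt\hbar$. In particular,
$$m_{N,t}(|p|^2)=\|\hbar\nabla_1\psi_t\|^2+\hbar\|\nabla f\|_2^2,\qquad m_{N,t}(|q|)=\langle|x_1|\rangle_t+O(\sqrt\hbar).$$
Let $\sigma(x)=\gamma_0(x,x)/N$. The Lieb–Thirring inequality [13], $\int\gamma(x,x)^{5/3}dx\le C\operatorname{Tr}(-\Delta\gamma)$ for $0\le\gamma\le1$, gives $\|\sigma\|_{5/3}\le C$. Since $V\in L^{5/2}+L^\infty$, we get $\|V*\sigma\|_\infty\le C$.

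The pair density of a Slater determinant is at most $N^2\sigma\otimes\sigma$, and $0\le V^{\beta_N}\le V$. Hence $\langle H_N\rangle_0\le CN$, and energy conservation bounds $\|\hbar\nabla_1\psi_t\|$ uniformly. Also
$$\Big|\frac d{dt}\langle\min(|x_1|,R)\rangle_t\Big|\le\|\hbar\nabla_1\psi_t\|.$$
Integrating and letting $R\to\infty$, we obtain
$$\sup_{N,\ t\le T}m_{N,t}(|q|+|p|^2)<\infty.\tag{5}$$

### Step 2. Random empirical measures

For bounded $a$ set $\mathsf T(a)=(2\pi\hbar)^{-3}\int a(z)|f_z\rangle\langle f_z|\,dz$. Then $\mathsf T(1)=1$ and $\|\mathsf T(a)\|\le\|a\|_\infty$. Direct integration gives
$$\mathsf T(e^{i(\xi\cdot q+\eta\cdot p)})=U_{\xi,\eta}\int e^{-i\sqrt\hbar\,\xi\cdot s}f\big(s-\tfrac{\sqrt\hbar}2\eta\big)f\big(s+\tfrac{\sqrt\hbar}2\eta\big)\,ds .$$
The scalar factor has modulus at most $1$ and tends to $1$. So $\|\mathsf T(a)-\operatorname{Op}(a)\|\to0$ for every symbol $a$.

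Draw $(z_1,\dots,z_N)$ from the probability density
$$(2\pi\hbar)^{-3N}|\langle f_{z_1}\otimes\dots\otimes f_{z_N},\psi_t\rangle|^2,$$
and let $P_{N,t}$ be the law of $\mu=N^{-1}\sum_j\delta_{z_j}$. The mean of $\mu$ is $m_{N,t}$. By (5), these laws are tight on the space of probability measures with the narrow topology.

For bounded $a_1,\dots,a_n$, uniformly in $t$,
$$\int\prod_r\mu(a_r)\,dP_{N,t}=\Big\langle\prod_r\frac1N\sum_j\mathsf T(a_r)_j\Big\rangle_t+O(1/N).\tag{6}$$
Indeed, after expanding both sides, the terms with distinct particle indices agree exactly. For symbols, the right side equals $\langle X(a_1)\cdots X(a_n)\rangle_t+o(1)$.

### Step 3. The limit laws

Fix $b_1,b_2,\dots\in\mathcal D$ dense in the real Schwartz space. For $a_1,\dots,a_n$ from this list, (2) gives
$$\frac d{dt}\langle X(a_1)\cdots X(a_n)\rangle_t=\sum_r\Big\langle X(a_1)\cdots\big(X(p\cdot\nabla_qa_r)+C_N(V^{\beta_N},a_r)\big)\cdots X(a_n)\Big\rangle_t.\tag{7}$$
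All factors are bounded uniformly in $N$: write $V^{\beta_N}=V^1+(V^{\beta_N}-V^1)$ and use the two lemmas and (4). Boundedness also extends (7) from $D(H_N)$ to all initial states.

By Arzelà–Ascoli and a diagonal argument, all these moments converge uniformly on $[0,T]$ along one subsequence. The bounded variables $\mu(b_n)$ determine $\mu$, so their joint moments determine its law. By tightness, $P_{N,t}$ converges weakly to a law $P_t$ for every $t$. Consequently, for all symbols,
$$\langle X(a_1)\cdots X(a_n)\rangle_t\to\int\prod_r\mu(a_r)\,dP_t.\tag{8}$$

*The law $P_t$ is concentrated on $\mathcal K$.* For $0\le a\in C_c$ we have $N^{-1}\operatorname{Tr}\mathsf T(a)=(2\pi)^{-3}\int a$. Thus (3) and (6) give
$$\int\mu(a)^n\,dP_t\le\Big((2\pi)^{-3}\int a\Big)^n.$$
Letting $n\to\infty$ shows that $\mu(a)\le(2\pi)^{-3}\int a$ almost surely. Apply this to a countable dense family of such $a$.

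*The initial law is $P_0=\delta_{m_0}$.* In a Slater determinant, the variance of $X(a)$ for $a\in\mathcal D$ is
$$N^{-2}\operatorname{Tr}\big(\gamma_0A(1-\gamma_0)A\big)\le\|A\|^2/N.$$
Its mean tends to $m_0(a)$, so the claim follows from (8).

### Step 4. The limit equation

Integrate (7) in time and replace $V^{\beta_N}$ by $V^\delta$. By Lemma 1 and (4), the error is $O(\beta_N^{1/2}+\delta^{1/2})$. Let $N\to\infty$, using Lemma 2, (8), dominated convergence, and the identity
$$\int\mu(a^k)\,\mu(e^{-ik\cdot q})\,\nu_\delta(k)\,dk=B(V^\delta;\mu,a).$$
Then let $\delta\to0$, using the bound on $B$ in Lemma 1. With $J\mu=(\mu(b_n))_{n\ge1}$, we obtain
$$\int F(J\mu)\,dP_t-F(Jm_0)=\int_0^t\!\!\int\sum_n\partial_nF(J\mu)\,L(\mu,b_n)\,dP_s\,ds\tag{9}$$
for every monomial $F$. Each coordinate is bounded, so polynomial approximation in $C^1$ extends (9) to all $C^1$ functions of finitely many coordinates.

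### Step 5. Superposition

For Schwartz $a$,
$$\int|\nabla V(q-q')||\nabla_pa(z)|\,dz\le C_a(1+|q'|)^{-2}.$$
Here $C_a$ can be taken to be a Schwartz seminorm of $a$, and such a seminorm therefore also bounds $\sup_{\mathcal K}|L(\cdot,a)|$.

Define $L_R$ by restricting the integral in $B$ to $|z'|\le R$. The kernel is then integrable, so $L_R(\cdot,a)$ is continuous on $\mathcal K$. Moreover $L_R\to L$ pointwise, so $L(\cdot,a)$ is Borel, and
$$|L(g,a)-L_R(g,a)|\le C_aR^{-2}\big(1+g(|p|^2)\big).\tag{10}$$

The map $J$ is a homeomorphism of $\mathcal K$ onto a compact subset of $\mathbb R^{\mathbb N}$. Put $c_n(Jg)=L(g,b_n)$ on this set and $c_n=0$ elsewhere. By (9), the superposition principle applies to $J_\#P_t$. Almost every resulting curve lies in $J\mathcal K$ at rational times, hence at all times.

Pulling back by $J$ gives a law $\Pi$ on $C([0,T];\mathcal K)$ with marginals $P_t$. Almost every curve starts at $m_0$ and satisfies (1) for all $b_n$, hence for all Schwartz $a$. By (5), lower semicontinuity and Tonelli, it also satisfies $\int_0^Tg_t(|p|^2)dt<\infty$. It is therefore a weak solution.

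Step 3 gives $m_{N,t}(b_n)\to m_t(b_n)$ uniformly in $t$. The densities are uniformly bounded, so this extends to all test functions in $L^1$. By (5), it then extends to all test functions in $L^\infty$. This proves (a).

Under uniqueness, $\Pi$ is a point mass. The argument applies to every subsequence and always yields the same limit, which proves (b). ∎

## 5. Proof of Theorem 2

This section is purely classical and uses two published results.

* **Lions–Perthame [14].** If $0\le m_0\in L^1\cap L^\infty$ and $m_0(|p|^k)<\infty$ with $k>3$, there is a nonnegative distributional solution in $C([0,T];L^1)$. Its $L^1$ and $L^\infty$ norms do not exceed those of $m_0$, and its momentum moments of every order below $k$ are bounded on $[0,T]$.
* **DiPerna–Lions [15].** Let $v\in L^1_tW^{1,1}_{\rm loc}$ be divergence-free, and let $h$ be a bounded solution of $\partial_th+\operatorname{div}(vh)=0$. For $\theta\in C^1$, the function $\theta(h)$ solves the same equation with datum $\theta(h_0)$.

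### Proof of (i)

**Characteristics.** Let $g$ be any weak solution with datum $m_0$. Put $K=-\nabla V$, $E=K*\rho$ and $v=(p,E)$. Optimizing $\rho\le CR^3+R^{-r}\int|p|^rg\,dp$ over $R$ gives
$$\int\rho^{1+r/3}\le C_r\,g(|p|^r).\tag{11}$$
By Hardy–Littlewood–Sobolev and interpolation,
$$\int|E|\rho\le C\|\rho\|_{3/2}^2\le C\|\rho\|_{5/3}^{5/3}\le Cg(|p|^2).$$
So $|v|g$ is integrable on $[0,T]\times\mathbb R^6$. Cutting off test functions shows that mass is conserved and that the superposition principle applies. It yields a random integral curve $Z_t=(q_t,p_t)$ of $v$ with law $g_t$.

**A maximum principle.** For a Borel set $S$, let $h_t\le g_t$ be the density of $Z_t$ on the event $\{Z_0\in S\}$. I claim that
$$h_t\le M_S:=\|m_01_S\|_\infty.\tag{12}$$
The density $h$ solves the continuity equation with field $v$, and $v\in L^1_tW^{1,1}_{\rm loc}$ by (11) and Calderón–Zygmund. By DiPerna–Lions, $(h-M_S)_+^2$ is a solution with zero datum. It is bounded by $g$, so its mass is conserved, and it vanishes.

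**Comparison.** Let $g'$ be the Lions–Perthame solution. By (11) with $6<r<k$, its field $E'$ is bounded. Couple its random characteristic $Z'$ to $Z$ so that $Z'_0=Z_0$, and set
$$d_t=\min(1,|Z_t-Z_t'|),\qquad R=1+T\|E'\|_\infty.$$
We always have $|p'_t|\le|p_0|+R$. On $\{d_t<1\}$ we also have $|p_t|\le|p_0|+R$.

Apply (12) to the shells $2^n\le1+|p|<2^{n+1}$. It follows that the law of $q_t'$, and the law of $q_t$ restricted to the event $\{d_t<1\}$, both have densities at most
$$C\sum_{n\ge0}2^{-n\alpha}(2^{n+1}+R)^3<\infty.$$

Let $\omega(r)=r(1-\log r)$, which is increasing and concave on $[0,1]$. We use the standard estimate
$$\int|K(x-y)-K(x'-y)|\,\sigma(y)\,dy\le C(\|\sigma\|_1+\|\sigma\|_\infty)\,\omega\big(\min(1,|x-x'|)\big).\tag{13}$$
For $r=|x-x'|<1$, it follows by bounding the two terms separately on $|y-x|<2r$, and their difference by $Cr|x-y|^{-3}$ elsewhere. For $r\ge1$, use $K\in L^1+L^\infty$.

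Let $(\tilde Z,\tilde Z')$ be an independent copy of $(Z,Z')$. Then
$$\begin{aligned}\mathbb E\,1_{d_t<1}|E_t(q_t)-E'_t(q_t')|\le{}&\mathbb E\,1_{d_t<1}|K(q_t-\tilde q_t)-K(q_t-\tilde q_t')|\\&+\mathbb E\,|K(q_t-\tilde q'_t)-K(q'_t-\tilde q'_t)|.\end{aligned}$$
Apply (13), integrating first over $q_t$ in the first term and over $\tilde q_t'$ in the second. Each term is at most $C\,\mathbb E\,\omega(d_t)$.

For almost every $t$,
$$\dot d_t\le1_{d_t<1}\big(|p_t-p'_t|+|E_t(q_t)-E'_t(q'_t)|\big).$$
Jensen's inequality now gives $\mathbb Ed_t\le C\int_0^t\omega(\mathbb Ed_s)\,ds$. Since $\int_0^1dr/\omega(r)=\infty$, Osgood's lemma yields $\mathbb Ed_t=0$. Hence $g=g'$.

### Proof of (ii)

Let $\mathcal S_M$ be the set of weak solutions with $\int_0^Tg_t(|p|^2)dt\le M$. It is equicontinuous by (1), and closed by (10) and Fatou's lemma. So it is compact in $C([0,T];\mathcal K)$, on which we fix a metric.

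Let $F_M\subset\mathcal X$ be the set of data admitting two solutions in $\mathcal S_M$ at distance at least $1/M$. By compactness, $F_M$ is closed. By (i), it contains no compactly supported datum. Such data are dense in $\mathcal X$: truncate, then dilate to restore unit mass. Thus each $F_M$ is nowhere dense.

Uniqueness holds outside $\bigcup_{M\in\mathbb N}F_M$, and Baire's theorem finishes the proof. ∎

## References

1. L. Chen, J. Lee, M. Liew, *Convergence towards the Vlasov–Poisson equation from the $N$-fermionic Schrödinger equation*, arXiv (April 2021).
2. H. Narnhofer, G. Sewell, Comm. Math. Phys. 79 (1981).
3. H. Spohn, Math. Methods Appl. Sci. 3 (1981).
4. F. Golse, T. Paul, Arch. Ration. Mech. Anal. 223 (2017).
5. P.-L. Lions, T. Paul, Rev. Mat. Iberoamericana 9 (1993).
6. M. Porta, S. Rademacher, C. Saffirio, B. Schlein, J. Stat. Phys. 166 (2017).
7. J. Chong, L. Lafleche, C. Saffirio, J. Eur. Math. Soc. 26 (2024).
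8. S. Fournais, M. Lewin, J. P. Solovej, Calc. Var. PDE 57 (2018).
9. N. Benedikter, M. Porta, B. Schlein, Comm. Math. Phys. 331 (2014).
10. G. Loeper, J. Math. Pures Appl. 86 (2006).
11. E. Miot, Comm. Math. Phys. 346 (2016).
12. L. Ambrosio, D. Trevisan, Anal. PDE 7 (2014).
13. E. Lieb, W. Thirring, Phys. Rev. Lett. 35 (1975).
14. P.-L. Lions, B. Perthame, Invent. Math. 105 (1991).
15. R. DiPerna, P.-L. Lions, Invent. Math. 98 (1989).
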